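\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hrel}{\mathsf H(\Gamma,K)}
\newcommand{\one}{\mathbf 1}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\newcommand{\result}[2]{\begin{center}\fbox{\parbox{0.88\linewidth}{\textbf{#1}\\[1mm]#2}}\end{center}}

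\title{A complete classification of 2d symmetry protected mixed states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study mixed states of $2d$ quantum spin systems with a finite symmetry group $\Gamma$, in which a normal subgroup $K$ acts as a strong symmetry. Two states are in the same phase if each can be turned into the other by a symmetric finite-depth channel. Ma, Zhang, Bi, Cheng and Wang predicted a classification of the invertible phases, including phases that exist only for mixed states. We prove that this classification is complete: the phases form the relative cohomology group $H^4(BG,B\Gamma;U(1))$, where $G=\Gamma/K$. We assume no translation invariance, tensor network form or Markov property, and weak symmetries may be anti-unitary. The proof also classifies pure $2d$ symmetry protected states by $H^3(\Gamma,U(1))$, without assuming a symmetric entangler.
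\end{abstract}

\tableofcontents

\section{Introduction}

A symmetry protected topological (SPT) state is a symmetric state that can be disentangled by a finite-depth circuit, although perhaps not by one whose gates are symmetric. For spin systems with a finite symmetry group $\Gamma$, Chen, Gu, Liu and Wen proposed that the $2d$ phases correspond to $H^3(\Gamma,U(1))$ \cite{CGLW}. Indices with values in this group were constructed in \cite{EN,Ogata,Sopenko}. Bols, De Roeck, De Wilde and Carvalho proved completeness for states with a \emph{symmetric entangler}, a preparing circuit that commutes with the symmetry as a whole, and left the general case open \cite{BDDC}.

This paper solves the classification problem in the larger setting of mixed states. We describe it first in finite-volume notation. A density matrix can be symmetric in the weak sense or in the strong sense:
\[
U_\gamma\rho U_\gamma^*=\rho\quad(\gamma\in\Gamma),\qquad\qquad U_k\rho\propto\rho\quad(k\in K).
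\]
The strong symmetries form a normal subgroup $K$, and we put $G=\Gamma/K$. A \emph{symmetric finite-depth channel} is a circuit of symmetric gates, followed by discarding degrees of freedom on which $K$ acts trivially. Thus the environment may exchange $G$-charge with the system, but not $K$-charge. We write $\rho\to\sigma$ if such a channel takes $\rho$ to $\sigma$. Two states are in the same phase if there are channels in both directions \cite{CPG,dGTS,MW}. Following \cite{MZBCW}, a state $\rho$ is \emph{invertible} if some stack $\rho\otimes\rho'$ is in the phase of a symmetric pure product state. The phases of invertible states are known as decohered average SPT phases.

Ma and Wang \cite{MW} proposed a classification of these phases for $\Gamma=K\times G$. Ma, Zhang, Bi, Cheng and Wang \cite{MZBCW} extended it to general group extensions. Their prediction is built from the groups $H^p(G,H^q(K,U(1)))$ with $p+q=3$ and $q\geq1$, which describe ways to decorate domain walls \cite{CLV}. Decorations whose only obstruction lies in $H^4(G,U(1))$ are forbidden for pure states but allowed for mixed states. They give the \emph{intrinsically mixed} phases. The predicted group is a relative cohomology group, which we denote by $\Hrel$. It fits into the exact sequence
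\begin{equation}\label{eq:les}
H^3(G,U(1))\to H^3(\Gamma,U(1))\to\Hrel\to H^4(G,U(1))\to H^4(\Gamma,U(1)).
\end{equation}
Our main result is Theorem~\ref{thm:main}.

\result{Classification of invertible mixed states}{Every invertible $2d$ mixed state is in the phase of an explicit model state. The phases form a group under stacking, and this group is $\Hrel$.}

For $\Gamma=K\times G$ the group is $H^3(\Gamma,U(1))/H^3(G,U(1))$. For $\Gamma=\Z_4$ with an anti-unitary generator and $K=\Z_2$, there is no nontrivial pure phase and exactly one nontrivial mixed phase. We also show that a channel in one direction between invertible states implies a channel in the other direction. In \cite{MZBCW} this was derived under the extra assumption that the complex conjugate of a state is an inverse. We prove that this assumption always holds in $2d$.

As a by-product, the same tools answer the two questions that \cite{BDDC} leaves open in $2d$ (Theorem~\ref{thm:pure}).

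\result{Classification of pure SPT states}{Pure $2d$ SPT states are classified by $H^3(\Gamma,U(1))$. After stacking with a product state, each of them has a symmetric entangler.}

Here is the idea of the proof. We attach to each site an ancilla whose basis states are labelled by $\Gamma$, and use the label as a local reference frame. An operation that breaks the symmetry becomes symmetric when it is performed relative to this frame. Suppose that such operations absorb a state, and that what is left over depends only on the images of the labels in $G$. Then the only other effect is a phase factor on the labels, which can be classified by homological algebra.

To absorb $\rho$, we prepare an inverse $\rho'$ relative to the frames and annihilate the pair. The difficulty is that walls between different frames leave a record in the environment, which dephases the labels. Dephasing of their images in $G$ is harmless, but dephasing along $K$ is not. We therefore erase the $K$-part of every wall. If the extension does not split, this leaves $K$-fluxes where walls meet, and near these points the prepared state is no longer $\rho'$. After the annihilation, however, charged matter survives only near those points, and there it can be moved into neutral ancillas.

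Invariants and models for mixed SPT phases have been obtained from the doubled Hilbert space \cite{MT}, from tensor networks satisfying injectivity conditions \cite{XLB,Guo}, and from categorical methods \cite{Wen}. We know of no earlier proof that general $2d$ invertible states with equal invariants are connected by channels. Ancillas carrying the regular representation were used to disentangle symmetries of spin chains in \cite{BDDC1,SS}. Viewing an SPT state as a family over a classifying space goes back to Kitaev, see \cite{Xiong,GJF}. The stacking argument in Section~\ref{sec:proof} adapts one from \cite{MZBCW}.

As in \cite{BDDC,MZBCW}, all circuits and channels here are exact and have finite depth. We do not treat approximate recovery channels such as those of \cite{SH}. Nor do we treat three dimensions, where the walls are $2d$ invertible states that are not known to be trivial.

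Section~\ref{sec:setup} contains the definitions and the main statements. Section~\ref{sec:families} constructs circuits that depend on local frames, and Section~\ref{sec:potentials} classifies the phase factors they produce. Mixed states are classified in Section~\ref{sec:mixed} and pure states in Section~\ref{sec:pure}. The homological algebra is in Appendix~\ref{app}.

\section{Setup and Main Result}\label{sec:setup}

\subsection{Spin systems and symmetries}

Fix a finite group $\Gamma$, a normal subgroup $K$, the quotient map $\pi:\Gamma\to G$, and a homomorphism $\epsilon:G\to\{\pm1\}$. We also regard $\epsilon$ as a function on $\Gamma$. We write $U(1)$ additively as $\T=\mathbb R/2\pi\Z$, and let $\gamma$ act on $\T$ by the sign $\epsilon(\gamma)$.

A \emph{system} $\cA$ consists of Hilbert spaces $\cH_j$, $j\in\Z^2$, of uniformly bounded dimension, each with a representation $U_j$ of $\Gamma$. The operator $U_j(\gamma)$ is unitary if $\epsilon(\gamma)=1$ and anti-unitary otherwise. We also write $\cA$ for the quasi-local algebra, $\beta_\gamma$ for the induced linear or anti-linear automorphism, and $\gamma\psi$ for the transform of a state $\psi$. Systems are stacked by taking tensor products at each site. Systems related by equivariant on-site unitaries are identified.

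A system is \emph{neutral} if $U_j(k)=1$ for all $j$ and all $k\in K$. A \emph{trivial state} is a product of unit vectors $\phi_j$ with $U_j(\gamma)\phi_j=\phi_j$ for all $\gamma$. We use the letter $\phi$ for any trivial state.

An \emph{inert copy} of a system has the same Hilbert spaces, but $\gamma$ acts by the identity or by complex conjugation in a chosen basis, according to $\epsilon(\gamma)$. It is neutral. If the original system has a given trivial state, we include $\phi_j$ in the basis, so that this state is also trivial on the copy.

The \emph{label system} $\cL$ has $\cH_j=\C[\Gamma]$, with $\gamma$ acting on basis vectors by $\ket\sigma\mapsto\ket{\gamma\sigma}$. The uniform superposition $\ket+$ defines a trivial state $\phi_+$. Every stack $\cA\otimes\cL$ has a trivial state, built from the vectors $\sum_\gamma U_j(\gamma)v_j\otimes\ket\gamma$. We denote label configurations by $x\in\Gamma^{\Z^2}$, and write $\bar x=\pi x\in G^{\Z^2}$.

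\subsection{Circuits and short-range entangled states}

A \emph{circuit} is a finite sequence of layers, each made of unitary gates with disjoint supports of bounded diameter. Its \emph{range} is the sum over the layers of the largest diameter, measured in the sup norm. The gates, including their phases, are part of the data. Commuting gates of bounded diameter, with boundedly many at each site, form a circuit once they are distributed over layers.

We write $W\psi$ for the state obtained by running $W$ on $\psi$. The circuit $W|_X$ keeps only the gates supported in $X$. A circuit is \emph{symmetric} if each gate is fixed by every $\beta_\gamma$.

A state is \emph{short-range entangled} (SRE) of range $r$ if it is obtained from a pure product state by a circuit of range at most $r$. We use three elementary facts.
\begin{itemize}
\item[(L1)] If $W$ has range $r$, the restriction of $W\psi$ to $X$ depends only on the gates and on the restriction of $\psi$ within distance $r$ of $X$.
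\item[(L2)] An SRE state of range $r$ factorizes over sets at distance greater than $2r$.
\item[(L3)] A state that agrees with an SRE state of range $r$ on all balls of radius $r$ is equal to it.
\end{itemize}
For (L3), undo the circuit and note that a pure product state is determined by its one-site restrictions.

\subsection{Symmetric channels and invertible states}

Let $\rho$ and $\sigma$ be states on $\cA$ and $\cB$. We write $\rho\to\sigma$ if there are
\begin{enumerate}
\item systems $\cA',\cB'$ with trivial states $\phi,\phi'$, and a neutral system $\cN$, such that $\cA\otimes\cA'=\cB\otimes\cB'\otimes\cN$;
\item a symmetric circuit $V$ such that $V(\rho\otimes\phi)$ restricts to $\sigma\otimes\phi'$ on $\cB\otimes\cB'$.
\end{enumerate}
This is the notion of channel used in \cite{MZBCW}, stabilized by trivial states. The relation is transitive and compatible with stacking. We write $\rho\leftrightarrow\sigma$ if it holds in both directions, and call the resulting classes \emph{phases}. All trivial states lie in one phase, denoted $\one$.

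A state $\rho$ is \emph{invertible} if $\rho\otimes\rho'\leftrightarrow\one$ for some state $\rho'$. No separate symmetry condition on $\rho$ is needed, since both the weak and the strong symmetry follow from invertibility (see Section~\ref{sec:reduction}).

\subsection{Model states}

Let $M^n$ be the group of functions $\Gamma^{n+1}\to\T$. It carries the usual simplicial differential $d$ and the action
\[
(\gamma f)(\sigma_0,\dots,\sigma_n)=\epsilon(\gamma)f(\gamma^{-1}\sigma_0,\dots,\gamma^{-1}\sigma_n).
\]
Functions of labels transform by the same rule. Let $\bar M^n\subset M^n$ consist of the functions that factor through $G^{n+1}$. The map $hf=f(1,\cdot,\dots,\cdot)$ preserves $\bar M$ and satisfies $dh+hd=1$ in positive degrees.

A \emph{relative cocycle} is an invariant $\nu\in M^3$ with $d\nu\in\bar M^4$. We define
\[
\Hrel=\frac{\{\text{relative cocycles}\}}{d(M^2)^\Gamma+(\bar M^3)^\Gamma}.
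\]
This is the third cohomology of the complex $M^\Gamma/\bar M^\Gamma$, that is, $H^4(BG,B\Gamma;\T)$. The sequence \eqref{eq:les} is the associated long exact sequence.

Cut each unit square of $\Z^2$ along its rising diagonal. List the vertices of a triangle $\Delta=(a,b,c)$ by increasing coordinate sum. Put $o(\Delta)=1$ if this order is counterclockwise, and $o(\Delta)=-1$ otherwise. For a relative cocycle $\nu$, consider the formal sum
\begin{equation}\label{eq:theta}
\theta_\nu(x)=\sum_{\Delta=(a,b,c)}o(\Delta)\,\nu(1,x_a,x_b,x_c).
\end{equation}
Exponentiating its terms gives a diagonal circuit $e^{i\theta_\nu}$ on $\cL$.

For $g\in G$, let $\ket g\in\C[\Gamma]$ be the normalized uniform superposition over the coset $\pi^{-1}(g)$. The model states are
\[
\rho_0=\bigotimes_j\frac1{|G|}\sum_{g\in G}\ket g\bra g,\qquad\qquad \rho_\nu=e^{i\theta_\nu}\rho_0 .
\]
If $d\nu=0$, we also have the pure state $\vartheta_\nu=e^{i\theta_\nu}\phi_+$ of \cite{CGLW}.

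\subsection{Classification}

\begin{theorem}[Classification of 2d invertible mixed states]\label{thm:main}
For every invertible state $\rho$ there is a unique class $\ind\rho=[\nu]\in\Hrel$ with $\rho\leftrightarrow\rho_\nu$. The index is an isomorphism from the monoid of phases of invertible states onto $\Hrel$. If $\rho$ and $\sigma$ are invertible and $\rho\to\sigma$, then $\rho\leftrightarrow\sigma$.
\end{theorem}

A \emph{pure SPT state} is a $\Gamma$-invariant SRE state. Two of them are \emph{stably equivalent} if, after stacking with trivial states, they are related by a symmetric circuit. Nothing is discarded in this definition, and $K$ plays no role.

\begin{theorem}[Classification of 2d pure SPT states]\label{thm:pure}
Every pure SPT state is stably equivalent to $\vartheta_\nu$ for a unique class $[\nu]\in H^3(\Gamma,\T)$, and this class is additive under stacking. After stacking with a trivial state, every pure SPT state is prepared from a trivial state by a circuit whose automorphism commutes with all $\beta_\gamma$.
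\end{theorem}

\begin{corollary}\label{cor}
The complex conjugate of an invertible state is an inverse of it. The phase of $\rho_\nu$ contains a pure SPT state if and only if $[d\nu]=0$ in $H^4(G,\T)$.
\end{corollary}

\section{Families of circuits}\label{sec:families}

\subsection{Defects along lines and at points}

The following is a form of the familiar fact that a pure state of a spin chain with strictly finite correlation length is prepared by a circuit.

\begin{lemma}\label{lem:line}
Let $Z$ be a point, or a line parallel to a coordinate axis. Let $\psi,\psi'$ be SRE states of range $r\geq1$ on the same system. Suppose that they agree on every ball of radius $r$ at distance at least $r'$ from $Z$. Then $\psi'=C\psi$ for a circuit $C$ of range $O(r+r')$, supported within distance $O(r+r')$ of $Z$. The positions of its gates depend only on $Z,r,r'$. If $Z$ is a point, $C$ is a single gate.
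\end{lemma}

\begin{proof}
Write $\psi=W\psi_0$, with $\psi_0$ a pure product state and $W$ of range at most $r$. Then $\xi=W^{-1}\psi'$ is SRE of range $2r$, and it equals $\psi_0$ outside the $(r+r')$-neighbourhood of $Z$. Hence it restricts to a pure state on this neighbourhood. It suffices to transform this restriction into $\psi_0$, and then to invert the gates and conjugate them by $W$. For a point, one unitary does this.

For a line we use Uhlmann's theorem in the following form. A state has a pure extension to an additional $n$-dimensional system if and only if the commutant of its GNS representation is the algebra of $m\times m$ matrices for some $m\leq n$. Any two such extensions differ by a unitary on the additional system. Since commutants multiply under tensor products, if a product of two states has such an extension, then so does each factor.

Split the strip into consecutive pieces $I_-,I_1,I_2,I_+$, where $I_1$ and $I_2$ have length $4r+1$. By (L2), the restriction of $\xi$ to $I_-\cup I_2\cup I_+$ factorizes between $I_-$ and $I_2\cup I_+$. It is purified by $I_1$, so $\xi|_{I_-}$ has a pure extension to $I_-\cup I_1$. Likewise $\xi|_{I_+}$ has a pure extension to $I_2\cup I_+$. The product of these extensions and $\xi$ both purify $\xi|_{I_-}\otimes\xi|_{I_+}$. Therefore a unitary on $I_1\cup I_2$ makes $\xi$ a product across the cut between $I_1$ and $I_2$.

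Partition the strip into such double blocks and apply all these unitaries. The result is a product across every cut, so it is a product of pure states on finite segments. A second layer takes it to $\psi_0$.
\end{proof}

\subsection{Equivariant families}

A \emph{family of circuits} assigns a circuit $W(x)$ to each label configuration. We require that the positions of the gates do not depend on $x$, and that each gate depends only on the labels within a bounded distance. The family is \emph{equivariant} if every gate $w$ satisfies $w(\gamma x)=\beta_\gamma(w(x))$. In that case the controlled gates $\sum_x\ket x\bra x\otimes w(x)$ form a symmetric circuit, which we denote by $\widehat W$.

A \emph{family of states} has the form $\psi_x=C(x)\psi_0$, with $C$ a family of circuits and $\psi_0$ a pure product state. It is \emph{equivariant} if $\gamma\psi_x=\psi_{\gamma x}$. We do not ask that $C$ be equivariant.

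The group $\Gamma$ acts freely on the label configurations of any nonempty finite set. So a choice that depends on finitely many labels, and solves an equivariant problem, can be \emph{made equivariantly}: we make it for one configuration in each orbit and transport it by $\beta$.

We often tile $\Z^2$ by squares $S$ of side $L$. The boundaries of these squares form a grid, with edges and vertices. We write $x_S$ for the label at the lower left site of $S$. Constants in $O(\cdot)$ never depend on $L$, which is chosen large at the end.

\begin{lemma}[Equivariant disentangling]\label{lem:disentangle}
Let $\psi_x$ be an equivariant family of states on a system with a trivial state $\phi$. Then there is an equivariant family of circuits with $W(x)\psi_x=\phi$ for all $x$. If every $\psi_x$ agrees with $\phi$ outside a fixed strip parallel to a coordinate axis, then $W$ can be chosen with support in a wider strip.
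\end{lemma}

\begin{proof}
After adding an on-site layer we may write $\psi_x=C(x)\phi$. Let $r\geq1$ bound both the range of $C$ and the distance over which its gates depend on the labels. For each $\gamma$, the circuit
\[
C^\gamma(x)=\beta_\gamma\big(C(\gamma^{-1}x)\big)
\]
also prepares $\psi_x$ from $\phi$. We disentangle the squares, then the edges, then the vertices.

\emph{Squares.} In each square $S$ apply the inverse of $C^{x_S}(x)|_S$. This is an equivariant family. The resulting state $\psi^1_x$ is SRE of range $2r$, and equals $\phi$ at distance greater than $2r$ from the grid.

\emph{Edges.} Let the edge $e$ separate $S$ from $S'$, and let $\ell$ be the line through $e$. Let $x^e$ agree with $x$ within distance $2L$ of $e$, and be equal to $x_S$ elsewhere. Apply to $\psi_{x^e}$ the inverses of $C^{x_S}(x^e)$ and $C^{x_{S'}}(x^e)$, truncated to the half-planes bounded by $\ell$ that contain $S$ and $S'$ respectively. Call the result $\psi^e$.

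This state depends equivariantly on finitely many labels. It is SRE of range $2r$ and equals $\phi$ away from $\ell$. By (L1), it agrees with $\psi^1_x$ on the part of $S\cup S'$ at distance greater than $2r$ from the boundary of $S\cup S'$.

Lemma~\ref{lem:line} gives a circuit of range $O(r)$ near $\ell$ that takes $\psi^e$ to $\phi$. Choose it equivariantly. Apply to $\psi^1_x$ those of its gates that lie along $e$ at distance at least $r_1$ from both endpoints. Here $r_1=O(r)$ is large enough that gates belonging to different edges are disjoint. By (L1), the new state $\psi_x^2$ equals $\phi$ outside balls of radius $O(r)$ around the vertices.

\emph{Vertices.} Each $\psi^2_x$ is SRE of range $O(r)$. For large $L$, (L2) shows that it is a product over these balls, and each factor is pure. Each factor depends equivariantly on finitely many labels. We take it to $\phi$ by a unitary chosen equivariantly.

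For the last claim, take $r$ larger than the width of the strip and let a grid line run along the strip. Omit the first step, put $\psi^e=\psi_{x^e}$, and treat only the edges and vertices on that line.
\end{proof}

The lemma also applies with $G$ in place of $\Gamma$, for neutral systems and labels $\bar x$.

\subsection{The phase of a family}

A \emph{potential} $\theta$ assigns a value $\theta(x)-\theta(x')\in\T$ to each pair of configurations that differ at finitely many sites. These differences must be additive, and the difference for a change at a single site must depend only on the labels within a fixed distance of that site.

A formal sum $\sum_X\theta_X$ of functions of the labels in sets $X$ of bounded diameter defines a potential. Conversely, every potential has a unique such expansion over nonempty $X$ that is \emph{normalized}, meaning that $\theta_X$ vanishes whenever one of its labels is $1$. It is given by M\"obius inversion \cite{Grimmett}:
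\begin{equation}\label{eq:mobius}
\theta_X(x)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}\big(\theta(x_Y)-\theta(x_\emptyset)\big),
\end{equation}
where $x_Y$ equals $x$ on $Y$ and $1$ elsewhere. Pairing terms that differ at a site $j\in X$ expresses $\theta_X$ through single-site differences at $j$. So $\theta_X=0$ if those differences vanish, and also if $X$ contains a site far from $j$.

Let $F$ be the $\Gamma$-module of potentials, and $\bar F$ the submodule of those that depend only on $\bar x$. By additivity and locality, a potential lies in $\bar F$ exactly when it vanishes on all pairs with $\bar x=\bar x'$. We put $\rho[\theta]=e^{i\theta}\rho_0$. This state depends only on $\theta$ modulo $\bar F$.

Now let $W$ be a family of circuits, and let $x,x'$ differ at finitely many sites. All but finitely many gates cancel in $W(x')^*W(x)$, so this is a well-defined local unitary. Suppose that $\psi$ is a pure state and that $W(x)\psi$ does not depend on $x$. Then this unitary fixes $\psi$, so it multiplies the GNS vector by a phase. The formula
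\begin{equation}\label{eq:phase}
e^{i(\theta(x)-\theta(x'))}=\psi\big(W(x')^*W(x)\big)
\end{equation}
therefore defines a potential, which we call the \emph{phase} of $W$ on $\psi$. If $W$ is equivariant and $\psi$ is invariant under a subgroup of $\Gamma$, then $\theta$ is invariant under that subgroup.

The controlled circuit transfers this phase to the labels. Let $\Lambda$ be finite, and let $x,x'$ differ only at sites far from its complement. Then
\begin{equation}\label{eq:kick}
\widehat W^*\,\big(\ket{x'}\bra x\big)_\Lambda\,\widehat W=\big(\ket{x'}\bra x\big)_\Lambda\otimes W(x')^*W(x).
\end{equation}
These matrix units span all local observables of $\cL$.

\section{Classification of potentials}\label{sec:potentials}

A potential is \emph{removable} if it is a sum of $\Gamma$-invariant terms of bounded diameter. In that case $e^{i\theta}$ can be written as a symmetric circuit. A potential is \emph{admissible} if it is $K$-invariant and $\gamma\theta-\theta\in\bar F$ for all $\gamma$.

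\begin{proposition}\label{prop:potentials}
\begin{enumerate}
\item[(a)] The map $\nu\mapsto\theta_\nu$ induces an isomorphism from $H^3(\Gamma,\T)$ onto the group of invariant potentials modulo removable ones.
\item[(b)] It induces an isomorphism from $\Hrel$ onto the group of admissible potentials modulo $\bar F$ and removable ones.
\item[(c)] An invariant potential whose single-site differences vanish throughout a half-plane is removable.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $L$, and attach to each $v\in\Z^2$ the block of sites $Lv+[0,L)^2$. Let $\Sigma$ be the cell complex of the square lattice formed by these $v$, or a single closed plaquette of it. For a cell $t$ of $\Sigma$, let $A(t)$ be the $\T$-valued functions of the labels in the blocks at the vertices of $t$. Put
\[
R^n=\prod_{\dim t=n}A(t),
\]
with the cellular coboundary. Define $\bar R^n$ in the same way, using functions of $\bar x$.

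M\"obius inversion splits $A(t)$ into the constants and the groups $A_X$ of normalized functions on nonempty sets $X$ of sites. The complex splits accordingly.
\begin{itemize}
\item The constants contribute the cohomology of $\Sigma$, which is $\T$ in degree $0$.
\item The group $A_X$ appears on all cells containing a smallest cell $t_X$. If $t_X$ is interior to $\Sigma$, this subcomplex has cohomology $A_X$, in degree $2$ only. If $t_X$ lies on the boundary, it is exact.
\end{itemize}
We obtain an exact sequence of $\Gamma$-modules
\[
0\to\T\to R^0\to R^1\to R^2\to Q_\Sigma\to0 .
\]
For the plane, $Q_\Sigma$ is the module $F_L$ of potentials each of whose terms lies in the four blocks of some plaquette, and the last map is summation. For a single plaquette, the image in $Q_\Sigma$ of a potential in $F_L$ is determined by its normalized terms in those four blocks. The same holds with bars, and uniqueness of the normalized expansion gives $\bar F_L=F_L\cap\bar F$. Thus $(R,\bar R)$ is a pair of resolutions in the sense of Appendix~\ref{app}.

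There is a morphism of pairs $(M,\bar M)\to(R,\bar R)$. It evaluates a $0$-cochain at the label of $Lv$. It sums a $1$-cochain over the unit edges from $Lv$ to $Lv'$. It sums a $2$-cochain, with signs $o(\Delta)$, over the triangles in the square spanned by a plaquette. This is a chain map by Stokes' formula, and it sends $dh\nu$ to $\theta_\nu$.

By Lemma~\ref{lem:resolution}, $\nu\mapsto\theta_\nu$ therefore induces isomorphisms
\[
H^3(\Gamma,\T)\cong F_L^\Gamma/\im(R^2)^\Gamma,\qquad\quad \Hrel\cong(F_L^K/\bar F_L)^G/\im(R^2)^\Gamma
\]
for every $L$. Each potential lies in $F_L$ for large $L$. A potential is removable exactly when it lies in $\im(R^2)^\Gamma$ for all large $L$. This proves (a) and (b).

For (c), take $L$ large and choose a plaquette whose blocks lie in the half-plane. The potential restricts to zero on this plaquette. Restriction is a morphism of resolutions, so by Lemma~\ref{lem:resolution} the class of the potential in $F_L^\Gamma/\im(R^2)^\Gamma$ vanishes.
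\end{proof}

\begin{lemma}\label{lem:loop}
Let $N$ be an equivariant family of circuits, and let $\phi,\phi'$ be trivial states with $N(x)\phi=\phi'$ for all $x$. Then the phase $\theta$ of $N$ on $\phi$ is removable.
\end{lemma}

\begin{proof}
Let $H$ be a coordinate half-plane, and let $\phi''$ be the trivial state that equals $\phi'$ on $H$ and $\phi$ elsewhere. The states $N(x)|_H\,\phi$ form an equivariant family that agrees with $\phi''$ outside a strip. Lemma~\ref{lem:disentangle} gives an equivariant family $W$, supported in a strip, with $W(x)N(x)|_H\,\phi=\phi''$.

Let $\theta'$ be the phase of this composite family. It is invariant. Its single-site differences agree with those of $\theta$ deep inside $H$, and vanish far outside $H$. By Proposition~\ref{prop:potentials}(c), both $\theta'$ and $\theta-\theta'$ are removable.
\end{proof}

\section{Classification of 2d invertible mixed states}\label{sec:mixed}

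Throughout this section we fix a set-theoretic section $s:G\to\Gamma$ of $\pi$.

\subsection{Stacking of model states}

For two label configurations $x,y$, a triangle $\Delta=(a,b,c)$ and $\mu\in M^3$, define the prism term
\[
p_\mu(\Delta)=\mu(x_a,y_a,y_b,y_c)-\mu(x_a,x_b,y_b,y_c)+\mu(x_a,x_b,x_c,y_c).
\]
If $\mu=d\eta$, this equals $\eta(y_a,y_b,y_c)-\eta(x_a,x_b,x_c)$ plus terms attached to the sides of $\Delta$. The side terms cancel in the signed sum over triangles. Since $\nu=dh\nu+hd\nu$, every relative cocycle satisfies
\begin{equation}\label{eq:prism}
\sum_\Delta o(\Delta)\,p_\nu(\Delta)=\theta_\nu(y)-\theta_\nu(x)+\sum_\Delta o(\Delta)\,p_{hd\nu}(\Delta)
\end{equation}
as an identity of potentials in $(x,y)$. Each term on the left is invariant. The last sum depends only on $\bar x$ and $\bar y$.

For $g\in G$, let $J_g$ be the real reflection of $\C[\Gamma]$ that exchanges $\ket+$ and $\ket g$, with $J_g=1$ if $G$ is trivial. Then $\beta_\gamma(J_g)=J_{\pi(\gamma)g}$. The span of the vectors $\ket g$ is a neutral representation, which we call $\C[G]$. It contains $\ket+$ and is preserved by $J_g$.

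\begin{lemma}\label{lem:stack}
We have $\rho_0\leftrightarrow\one$ and $\rho_\nu\otimes\rho_{\nu'}\leftrightarrow\rho_{\nu+\nu'}$. The phase of $\rho_\nu$ depends only on $[\nu]$. If $d\nu=0$, then $\vartheta_\nu\to\rho_\nu$.
\end{lemma}

\begin{proof}
Give each site an ancilla $\C[G]$ in the state $\ket+$. Applying the symmetric gates $\sum_\sigma\ket\sigma\bra\sigma\otimes J_{\pi\sigma}$ and discarding the ancillas takes $\phi_+$ to $\rho_0$. This channel commutes with diagonal circuits, so it also takes $\vartheta_\nu$ to $\rho_\nu$.

Conversely, $\rho_0$ is supported on the subspace $\C[G]$ at each site. Swap this subspace with the ancilla, and act as the identity on its complement. This symmetric gate leaves the labels in the state $\phi_+$, so $\rho_0\to\one$.

By \eqref{eq:prism}, the symmetric gates $e^{-io(\Delta)p_{\nu'}(\Delta)}$ take $\rho_\nu\otimes\rho_{\nu'}$ to $\rho_{\nu+\nu'}\otimes\rho_0$. Finally, dependence on $[\nu]$ alone follows from Proposition~\ref{prop:potentials}(b).
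\end{proof}

In particular, $\rho_\nu$ is invertible, with inverse $\rho_{-\nu}$.

\subsection{Nonzero classes cannot be erased}

\begin{proposition}\label{prop:rigid}
If $\rho_\nu\to\one$, then $[\nu]=0$.
\end{proposition}

\begin{proof}
By assumption there is a symmetric circuit $V$ on a system $\cL\otimes\cA'=\cC\otimes\cN$, with $\cN$ neutral, such that $V(\rho_\nu\otimes\phi)$ is trivial on $\cC$. After adding ancillas $\C[G]$, we may assume that $\cN$ has a trivial state.

The state $\rho_\nu$ is the uniform average of the pure states $\psi_{\bar x}=e^{i\theta_\nu}\bigotimes_j\ket{\bar x_j}$. The restriction of $V(\psi_{\bar x}\otimes\phi)$ to a site depends on finitely many of the $\bar x_j$, and each choice of these has positive probability. Since a trivial state is pure, it follows that for every $\bar x$,
\[
V(\psi_{\bar x}\otimes\phi)=\phi_{\cC}\otimes\chi_{\bar x}
\]
for some state $\chi_{\bar x}$ on $\cN$.

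Write $y$ for the basis labels of this copy of $\cL$, and treat $x$ as a parameter. Let $P(x)$ consist of the reflections $J_{\bar x_j}$, followed by the diagonal gates $e^{io(\Delta)p_\nu(\Delta)}$. This is an equivariant family. By \eqref{eq:prism} we have $P(x)\phi_+=\psi_{\bar x}$, and
\begin{equation}\label{eq:Pphase}
P(x')^*P(x)=e^{-i(\theta_\nu(x)-\theta_\nu(x'))}\qquad\text{whenever }\bar x=\bar x'.
\end{equation}

Let $\hat\cC$ be an inert copy of $\cC$, with trivial state $\hat\phi$. The states $\hat\phi\otimes\chi_{\bar x}$ live on a neutral system and are $G$-equivariant. They form a family of states, since they are prepared by $VP(s(\bar x))$ acting with $\hat\cC$ in place of $\cC$. Lemma~\ref{lem:disentangle}, applied to the group $G$, gives an equivariant family $Y(\bar x)$ that takes them to a trivial state.

Thus $N(x)=Y(\bar x)VP(x)$ is $\Gamma$-equivariant and takes a trivial state to a trivial state. Its phase $\theta$ is removable by Lemma~\ref{lem:loop}. By \eqref{eq:Pphase}, $\theta+\theta_\nu$ vanishes on pairs with $\bar x=\bar x'$, so it lies in $\bar F$. Proposition~\ref{prop:potentials}(b) now gives $[\nu]=0$.
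\end{proof}

\subsection{Every invertible state reaches a model state}\label{sec:reduction}

\begin{proposition}\label{prop:reduce}
If $\rho$ is invertible, then $\rho\to\rho[\theta]$ for some admissible potential $\theta$.
\end{proposition}

\begin{proof}
Let $\rho$ live on $\cA$, and let $\rho'$ be an inverse on $\cB$. We absorb into $\rho'$ all trivial states that occur as ancillas in $\one\to\rho\otimes\rho'$ and $\rho\otimes\rho'\to\one$, together with a copy of $\phi_+$. Then $\cB$ has a trivial state, and the following hold.
\begin{itemize}
\item[(H1)] $\rho\otimes\rho'$ is the restriction of an invariant SRE state $\Psi$ on $\cA\otimes\cB\otimes\cN$.
\item[(H2)] There are a decomposition $\cA\otimes\cB=\cC\otimes\cN'$ with $\cN'$ neutral, and a symmetric circuit $V$, such that $V(\rho\otimes\rho')$ is trivial on $\cC$.
\end{itemize}
In particular $\rho$ is invariant. Let $r\geq1$ bound the ranges of $\Psi$ and $V$.

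\medskip\noindent\emph{Step 1: Two purifications.}
Let $\cE$ be an inert copy of $\cB\otimes\cN$, and $\cD$ an inert copy of $\cA\otimes\cN$. Regard $\Psi$ as a state $\Psi_A$ on $\cA\otimes\cE$, and also as a state $\Psi_B$ on $\cB\otimes\cD$. These purify $\rho$ and $\rho'$. The system $\cE$ is used only in the analysis, and our channel will not act on it.

By (H2), the state $V(\Psi_A\otimes\Psi_B)$ is trivial on $\cC$, and all its other systems are neutral. So it is $K$-invariant. Since $V$ is symmetric, $\Psi_A\otimes\Psi_B$ is $K$-invariant, and hence so are $\Psi_A$ and $\Psi_B$ separately. This is the strong symmetry of $\rho$ and $\rho'$.

Write the original action of $\gamma$ at site $j$ of $\cA\otimes\cN$ as the inert action followed by a unitary $u_j(\gamma)$. Then $u_j(\gamma\gamma')=u_j(\gamma)\beta_\gamma(u_j(\gamma'))$, where $\beta$ is the inert action on $\cD$. For a function $f:\Z^2\to\Gamma$, put
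\[
\Psi[f]=\Big(\bigotimes_ju_j(f_j)^{-1}\Big)\Psi_B .
\]
The invariance of $\Psi$ says that $\gamma\Psi_B=\Psi[\gamma]$, where $\gamma$ also denotes the constant function. It follows that
\begin{equation}\label{eq:frames}
\gamma\Psi[f]=\Psi[\gamma f]\quad(\gamma\in\Gamma),\qquad\qquad\Psi[kf]=\Psi[f]\quad(k\in K).
\end{equation}
The second identity holds because $K$ acts only on $\cB$ and fixes $\Psi_B$. Each $\Psi[f]$ is SRE of range $r$ and restricts to $\rho'$ on $\cB$. Its restriction to a set $X$ depends only on $f|_X$.

\medskip\noindent\emph{Step 2: Erasing the $K$-part of the walls.}
Take a grid of spacing $L$. For a grid line $\ell$ and $a,b\in\Gamma$, let $\Psi_\ell[a,b]$ be $\Psi[f]$ with $f=a$ to the left of (or below) $\ell$ and $f=b$ on the other side. Put
\[
b^\circ=a\,s\big(\pi(a^{-1}b)\big)\in Kb .
\]
By \eqref{eq:frames}, the states $\Psi_\ell[a,b]$ and $\Psi_\ell[a,b^\circ]$ agree on each of the two half-planes. The second state depends only on $\pi a$ and $\pi b$, and we call it the \emph{standard wall}. Lemma~\ref{lem:line} gives a circuit $C_\ell(a,b)$ of range $O(r)$ near $\ell$ that takes the first state to the second. We choose it equivariantly in $(a,b)$.

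Next let $v$ be a vertex, and let $q=(q_1,\dots,q_4)\in\Gamma^4$ label the four quadrants at $v$. Start from $\Psi[f]$, where $f$ equals $q_i$ on the $i$th quadrant. Along each of the four half-lines, apply the gates of the corresponding circuit $C_\ell$ that lie at distance at least $r_1$ from $v$. Here $r_1=O(r)$ is large enough that gates on different half-lines are disjoint. Call the result $\Phi_v[q]$. It is SRE of range $O(r)$ and is equivariant in $q$.

By (L1), on any ball of radius $R$ at distance at least $c(R+r)$ from $v$, the state $\Phi_v[q]$ agrees with a standard wall, for a suitable constant $c$. On such balls it therefore depends only on $\pi q$, and it restricts to $\rho'$ on $\cB$.

Define $q^\circ$ by $q_i^\circ=q_1s(\pi(q_1^{-1}q_i))$. Then $\pi q^\circ=\pi q$ and $(\gamma q)^\circ=\gamma q^\circ$. Moreover,
\begin{equation}\label{eq:fibre}
\pi q'=\pi q\quad\Longrightarrow\quad q'^{\,\circ}=kq^\circ,\qquad\text{where }k=q_1'q_1^{-1}\in K.
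\end{equation}
By the point case of Lemma~\ref{lem:line}, a gate $w_v(q)$ within distance $O(r)$ of $v$ takes $\Phi_v[q]$ to $\Phi_v[q^\circ]$. We choose it equivariantly.

We now patch these local constructions together. Given $x$, start from $\Psi[f]$ with $f=x_S$ on each square $S$. Along each edge, apply the gates of $C_\ell(x_S,x_{S'})$ that lie at distance at least $r_1$ from both endpoints. At each vertex, apply $w_v(q)$, where $q$ lists the labels $x_S$ of the four adjacent squares.

The resulting states $\Phi_x$ form an equivariant family, and each is SRE of range $O(r)$. For large $L$, the state $\Phi_x$ agrees with $\Phi_v[q^\circ]$ on the square of side $3L/2$ centred at $v$. By Lemma~\ref{lem:disentangle}, there is an equivariant family of circuits $P(x)$ on $\cB\otimes\cD$ with $P(x)\phi=\Phi_x$.

\medskip\noindent\emph{Step 3: Annihilation.}
By (H2) and (L1), the state $V(\Psi_A\otimes\Phi_v[q^\circ])$ is trivial on $\cC$ outside a ball $D_v$ of radius $O(r)$ around $v$. Add an inert copy $\hat\cC$ of $\cC$ in its trivial state $\hat\phi$. Let $T_v$ be the gate that swaps $\cC$ and $\hat\cC$ on $D_v$, and put
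\[
\Xi_v[q]=\beta_{q_1}(T_v)\,V\big(\Psi_A\otimes\Phi_v[q^\circ]\otimes\hat\phi\big).
\]
This state is trivial on all of $\cC$, because the trivial vectors of $\cC$ and $\hat\cC$ are invariant. Hence it is $K$-invariant.

Suppose that $\pi q'=\pi q$, and let $k$ be as in \eqref{eq:fibre}. The $K$-invariance of $\Psi_A$, the symmetry of $V$ and the equivariance of $\Phi_v$ give
\[
\Xi_v[q']=k\,\Xi_v[q]=\Xi_v[q].
\]
So $\Xi_v[q]$ depends only on $\pi q$.

Let $T(x)$ be the layer of all gates $\beta_{q_1}(T_v)$, and put
\[
W(x)=T(x)\,V\,P(x),\qquad\qquad\Xi_x=W(x)(\Psi_A\otimes\phi),
\]
where $\phi$ is now the trivial state of $\cB\otimes\cD\otimes\hat\cC$. The family $W$ is equivariant and does not act on $\cE$.

Since $\Xi_x=T(x)V(\Psi_A\otimes\Phi_x\otimes\hat\phi)$, this state is SRE of range $O(r)$. For large $L$, on every ball of that radius it agrees with one of the states $\Xi_v[q]$. By (L3), $\Xi_x$ depends only on $\bar x$. It is also trivial on $\cC$.

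\medskip\noindent\emph{Step 4: The phase is admissible.}
Add one more inert copy $\check\cC$ of $\cC$, in its trivial state. Take the circuit that prepares $\Xi_{s(\bar x)}$ from a product state, let it act on $\check\cC$ in place of $\cC$, and call its inverse $Y(\bar x)$. This family acts only on neutral systems and depends only on $\bar x$, so it is $K$-equivariant.

The family $Y(\bar x)W(x)$ takes the $K$-invariant pure state $\Psi_A\otimes\phi$ to a state that does not depend on $x$. Its phase $\theta$ is therefore a $K$-invariant potential. If $\bar x=\bar x'$, the circuits $Y$ cancel in \eqref{eq:phase}, and we get
\begin{equation}\label{eq:fibrephase}
e^{i(\theta(x)-\theta(x'))}=(\rho\otimes\phi)\big(W(x')^*W(x)\big).
\end{equation}
Now $\rho\otimes\phi$ is $\Gamma$-invariant and $W$ is $\Gamma$-equivariant. Thus $\gamma\theta-\theta$ vanishes on all such pairs, so it lies in $\bar F$. Hence $\theta$ is admissible.

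\medskip\noindent\emph{Step 5: The channel.}
By Lemma~\ref{lem:stack}, $\rho\to\rho_0\otimes\rho\otimes\phi$. Apply the symmetric circuit $\widehat W$. The output is trivial on $\cC$, since this holds for every value of the labels.

The state $\rho_0$ vanishes on the matrix unit $\ket{x'}\bra x$ unless $\bar x=\bar x'$. By \eqref{eq:kick} and \eqref{eq:fibrephase}, the output therefore restricts to $\rho[\theta]$ on the labels. The remaining systems $\cN'$, $\cD$ and $\hat\cC$ are neutral, and we discard them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose first that $\rho_\mu\to\rho_\nu$. By Lemma~\ref{lem:stack},
\[
\rho_{\mu-\nu}\to\rho_\mu\otimes\rho_{-\nu}\to\rho_\nu\otimes\rho_{-\nu}\to\one .
\]
Proposition~\ref{prop:rigid} gives $[\mu]=[\nu]$, and hence $\rho_\mu\leftrightarrow\rho_\nu$.

Now let $\rho$ be invertible, with inverse $\rho'$. By Propositions~\ref{prop:reduce} and \ref{prop:potentials}(b), there are relative cocycles with $\rho\to\rho_\nu$ and $\rho'\to\rho_{\nu'}$. Then
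\[
\rho_{-\nu'}\to\rho_{-\nu'}\otimes\rho'\otimes\rho\to\rho_{-\nu'}\otimes\rho_{\nu'}\otimes\rho\to\rho\to\rho_\nu .
\]
By the first paragraph, $\rho_\nu\leftrightarrow\rho_{-\nu'}$. Therefore $\rho\leftrightarrow\rho_\nu$.

The first paragraph also shows that $[\nu]$ is unique, and that a channel between invertible states forces their indices to agree. By Lemma~\ref{lem:stack}, the index is additive and surjective, and states with equal index lie in the same phase. \qed

\section{Classification of 2d pure SPT states}\label{sec:pure}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
Let $\psi$ be a pure SPT state. After stacking with $\phi_+$, its system has a trivial state $\phi$. Apply Lemma~\ref{lem:disentangle} to the constant family $\psi_x=\psi$. We obtain an equivariant family with $W(x)\psi=\phi$, whose phase $\theta$ is invariant. By \eqref{eq:kick},
\[
\widehat W(\phi_+\otimes\psi)=(e^{i\theta}\phi_+)\otimes\phi .
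\]
The automorphism defined by $e^{i\theta}$ depends only on the potential $\theta$, so it commutes with the symmetry. Thus $\widehat W^{-1}e^{i\theta}$ is a symmetric entangler for $\phi_+\otimes\psi$. By Proposition~\ref{prop:potentials}(a), $\psi$ is stably equivalent to some $\vartheta_\nu$, and the stable class of $\vartheta_\nu$ depends only on $[\nu]\in H^3(\Gamma,\T)$.

When $d\nu=0$, the last sum in \eqref{eq:prism} is absent. It follows that $\vartheta_\nu\otimes\vartheta_{\nu'}$ is stably equivalent to $\vartheta_{\nu+\nu'}$. For uniqueness, it therefore suffices to consider a symmetric circuit $V$ that takes $\vartheta_\nu\otimes\phi$ to a trivial state.

Let $P(x)$ consist of the gates $e^{io(\Delta)p_\nu(\Delta)}$. By \eqref{eq:prism}, it takes $\phi_+$ to $\vartheta_\nu$ with phase $-\theta_\nu$. Lemma~\ref{lem:loop}, applied to $VP(x)$, shows that $\theta_\nu$ is removable. Hence $[\nu]=0$.
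\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Taking complex conjugates of all systems, states and gates turns $\rho\leftrightarrow\rho_\nu$ into $\bar\rho\leftrightarrow\rho_{-\nu}$. This proves the first claim.

If $d\nu=0$, then $\vartheta_\nu$ is invertible and $\vartheta_\nu\to\rho_\nu$, so $\ind\vartheta_\nu=[\nu]$. By Theorem~\ref{thm:pure}, the indices of pure SPT states therefore form the image of $H^3(\Gamma,\T)$ in $\Hrel$. The second claim follows from the exactness of \eqref{eq:les}.
\end{proof}

\appendix

\section{Relative group cohomology}\label{app}

We refer to \cite{Brown} for standard facts on group cohomology. A \emph{resolution} for $\Gamma$ is an exact sequence of $\Gamma$-modules
\[
0\to\T\to R^0\to R^1\to R^2\to Q\to0
\]
in which each $R^n$ is a product of modules of $\T$-valued functions on free $\Gamma$-sets. Such modules are coinduced, so they have no cohomology in positive degrees. A \emph{pair} $(R,\bar R)$ consists of a resolution for $\Gamma$ and a sequence of submodules, fixed by $K$, that forms a resolution for $G$. We put
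\[
\mathcal T(R)=Q^\Gamma/\im(R^2)^\Gamma,\qquad\qquad\mathcal T(R,\bar R)=(Q^K/\bar Q)^G/\im(R^2)^\Gamma .
\]
The standard pair is $(M,\bar M)$, with $Q=\ker(d:M^3\to M^4)$. By definition, $\mathcal T(M)=H^3(\Gamma,\T)$.

\begin{lemma}\label{lem:resolution}
A morphism of resolutions, or of pairs, that is the identity on $\T$ induces an isomorphism on $\mathcal T$. The map $\nu\mapsto dh\nu$ induces an isomorphism $\Hrel\to\mathcal T(M,\bar M)$.
\end{lemma}

\begin{proof}
Dimension shifting gives natural isomorphisms $\mathcal T(R)\cong H^3(\Gamma,\T)$ and $H^1(\Gamma,Q)\cong H^4(\Gamma,\T)$, and likewise for $G$. This proves the claim for resolutions.

For a pair, take the long exact $G$-cohomology sequence of $0\to\bar Q\to Q^K\to Q^K/\bar Q\to0$. The inflation map $H^1(G,Q^K)\to H^1(\Gamma,Q)$ is injective. So we obtain a natural exact sequence
\[
\mathcal T(\bar R)\to\mathcal T(R)\to\mathcal T(R,\bar R)\to H^1(G,\bar Q)\to H^1(\Gamma,Q).
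\]
A morphism of pairs induces isomorphisms on the four outer terms. By the five lemma, it induces one on the middle term.

For a relative cocycle, $dh\nu=\nu-hd\nu$ is closed and differs from the invariant cochain $\nu$ by an element of $\bar M^3$. It therefore defines a class in $\mathcal T(M,\bar M)$. This class vanishes exactly when $\nu\in d(M^2)^\Gamma+(\bar M^3)^\Gamma$.

For surjectivity, let $z\in Q^K$ satisfy $gz-z\in\bar Q$ for all $g\in G$. Since $H^1(G,\bar M^3)=0$, there is $m\in\bar M^3$ such that $\nu=z+m$ is invariant. Then $d\nu=dm\in\bar M^4$, and $dh\nu=z+dhm$ equals $z$ modulo $\bar Q$.
\end{proof}

We finally compare with the form of the prediction in \cite{MZBCW}. The complex $M^K/\bar M$ consists of $G$-modules without higher cohomology, and its $G$-invariants form $M^\Gamma/\bar M^\Gamma$. Its own cohomology is $H^q(K,\T)$ for $q\geq1$, and zero for $q=0$. Hence $\Hrel$ is computed by the Lyndon--Hochschild--Serre spectral sequence $H^p(G,H^q(K,\T))$ with the row $q=0$ deleted. This is the decorated domain wall classification.

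For the example in the introduction, let $\Gamma=\Z_4$ and $K=\Z_2$, with $\epsilon$ nontrivial. Then $H^3(\Gamma,\T)=0$ and $H^4(G,\T)=\Z_2$. Inflation to $\Gamma$ in degree four is multiplication by $|K|^2$, so it vanishes. By \eqref{eq:les}, $\Hrel=\Z_2$.

\end{document}
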